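\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The massive modular generator]{Singular Green operators and the
modular generator of a double cone for the massive free field}
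\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the generator $K_m$ of the one-particle vacuum modular group of a
double cone, for the free scalar field of mass $m$ in $d\ge2$ space dimensions.
For $m=0$ it is a differential operator. It has long been conjectured that a
positive mass changes it only by a term of lower order. We show that $K_m-K_0$
is bounded, for every $m>0$. For $d=3$ it is not compact, so the order zero
cannot be improved. It follows that the component of $K_m$ acting on the
momentum data is not a multiplication operator in any angular momentum sector.
The proof represents the mass correction to the vacuum, on the boundary of the
cone, as a rapidly convergent series of singular Green type with coefficients
acting on the sphere, and estimates its effect on a resolvent.

\smallskip\noindent{\it Math.\ classification:} 81T05 -- 46L60 -- 35S15
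\end{abstract}
\maketitle

\section{Introduction}

In their study of the local algebras of the massless scalar field, Hislop and
Longo \cite{HL} determined the vacuum {\it modular group} of a double cone: it
is the flow of a conformal Killing field. For a wedge, the modular group
consists of boosts whatever the mass, by Bisognano and Wichmann \cite{BW}. For a
double cone and a positive mass there is no symmetry to use, and the structure
of the modular group has remained an open problem.

Let us describe the operator in question in a way that is suited to resolvent
methods. Let $B$ be the open unit ball in $\R^d$, the base of the double cone
$O=\{|t|+|x|<1\}$, and let $\omega=(m^2-\Delta)^{1/2}$. For complex Cauchy data
$f=(f_0,f_1)$ supported in $B$, set
\begin{equation}\label{forms}
q_m^\pm(f)=\tfrac12\|\omega^{1/2}f_0\pm i\omega^{-1/2}f_1\|^2,\qquad
\mu_m=q_m^++q_m^-,\qquad \sigma=q_m^+-q_m^-.
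\end{equation}
The form $\sigma(f,g)=i\ang{f_0,g_1}-i\ang{f_1,g_0}$ does not depend on $m$.
Define $Z_m$ by $\sigma(f,g)=\mu_m(f,Z_mg)$. The modular generator is
\begin{equation}\label{Km}
K_m=\log\frac{1+Z_m}{1-Z_m}=\int_{-1}^1(1-\tau Z_m)^{-1}Z_m\,d\tau .
\end{equation}
It has the block form $K_mf=2\pi i\,(M_mf_1,-L_mf_0)$. The result of \cite{HL},
in the form given for all $d\ge2$ by Longo and Morsella \cite{LM}, is
\begin{equation}\label{K0}
M_0=w,\qquad L_0=-\Div w\nabla+\nu,\qquad
\text{where } w=\tfrac12(1-|x|^2),\quad \nu=\tfrac12(d-1).
\end{equation}

Formulas equivalent to \eqref{Km} go back to Figliolini and Guido \cite{FG}.
They are hard to use for the following reason. A wave packet of frequency $k$
belongs to a part of the spectrum of $Z_m$ at a distance $e^{-ck}$ from $\pm1$.
Thus even a smoothing perturbation of $Z_m$ can change the leading part of its
logarithm, and a symbolic calculus gives no information.

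Fredenhagen \cite{F} showed that the modular action becomes geometric
asymptotically near the edge of the double cone. Schroer and Wiesbrock \cite{SW}
conjectured that $K_m$ has the same leading part as $K_0$ everywhere, the
difference being a pseudodifferential operator of lower order; see also Saffary
\cite{Sa}. In the physics literature the corresponding expectation is that local
temperatures do not depend on the mass (Arias, Blanco, Casini and Huerta
\cite{ABCH}). Brunetti and Moretti \cite{BM} announced that the difference has
order zero. They passed to characteristic data on $\partial O$, an idea that we
take over. Their argument requires the vacuum to be independent of $m$ in these
data, and we shall see that it is not. Bostelmann, Cadamuro and Minz \cite{BCM}
found numerically that $M_m$ is close to a multiplication operator but depends
on the mass and on the angular momentum. They left open whether it is exactly a
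multiplication operator in each sector. For fermions in one space dimension
there is a first-order calculation for small mass \cite{CFM}. We know of no
earlier proof that $K_m-K_0$ has lower order than $K_0$ for any $m>0$.

We shall show that $K_m-K_0$ is {\it bounded} on the space of Cauchy data with
finite one-particle norm, for all $m>0$ and $d\ge2$. For $d=3$ we show that it
is not compact. This may be unexpected, since the mass term in the field
equation is a compact perturbation. We also show that $M_m$ is not a
multiplication operator in any sector, and that it does depend on the angular
momentum. This settles the assertion on the order in the conjecture, and the
question from \cite{BCM}. We do not prove that $K_m-K_0$ is pseudolocal, so its
membership in a standard symbol class remains open.

The form of our series expansion follows Grubb and Schrohe \cite{GS}. They had to study
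functions of a boundary problem that lie outside the symbolic calculus, and
worked with resolvents instead. They wrote a singular Green operator as a series
$\sum\Phi_jC_{jk}\Phi_k^*$, where the Poisson operators $\Phi_j$ come from
Laguerre functions of the normal variable and the rapidly decreasing $C_{jk}$
act on the boundary \cite[Lemma B.6]{GS}. Compositions with the resolvent then
reduce to explicit integrals in one variable.

Here the boundary is the sphere $\partial B$, and the normal variable runs along
the light rays that end on it. The mass correction $G$ to the vacuum has just
such an expansion, with quotients of Gamma functions in place of the Laguerre
functions. The main step is a count of the terms. At the distance $e^{-2\pi b}$
from the spectrum, the resolvent sees only $O(\sqrt b)$ terms of the series, and
this is exactly the range in which Markov's inequality on an interval of length
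$b$ has a bounded constant. Together with the positivity of the massive vacuum,
this confines the change in the resolvent to a spectral window of bounded width.
Noncompactness is then detected by the trace of that change.

\section{Preliminaries}

Throughout, $d\ge2$ and $S=\partial B$. Scalar products are antilinear in the
first entry, and $\ang\lambda=(1+|\lambda|^2)^{1/2}$. Positive constants $C,c$
may depend on $d$ and $m$. Other double cones are reduced to $O$ by Poincar\'e
transformations and scaling.

Let $\cD=C_0^\infty(B)^2$. Since $d\ge2$, the norms $\mu_m^{1/2}$, $m\ge0$, are
equivalent on $\cD$. The completion is
\[
\cH=\{f\in H^{1/2}(\R^d)\oplus H^{-1/2}(\R^d)\mid
\operatorname{supp}f\subset\overline B\}.
\]
The map $f\mapsto\omega^{1/2}f_0+i\omega^{-1/2}f_1$ takes the real elements of
$\cH$ onto a standard subspace of $L^2(\R^d)$. The modular operator of the local
algebra is the second quantization of the modular operator $\delta_m$ of this
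subspace \cite{EO}, \cite{FG}. The Tomita involution corresponds to
$f\mapsto\bar f$, and $q_m^+(\bar f)=q_m^-(f)$. Hence $-\log\delta_m$
corresponds to \eqref{Km}.

The operator $Z_m$ is a selfadjoint contraction in $(\cH,\mu_m)$ without the
eigenvalues $\pm1$. By the spectral theorem, $f\in D(K_m)$ if and only if the
integrals over $[-T,T]$ in \eqref{Km}, applied to $f$, stay bounded for $T\to1$;
they then converge to $K_mf$. The block form of $K_m$ holds because
$(f_0,f_1)\mapsto(f_0,-f_1)$ preserves $\mu_m$ and reverses $\sigma$.

From \cite{HL}, \cite{LM} we use that $e^{-isK_0}$ acts on solutions of the wave
equation by the flow of $2\pi X$, where
\begin{equation}\label{X}
X=\tfrac12(1-|x|^2-t^2)\partial_t-t\,x\cdot\nabla-\nu t,\qquad
\Box X=(X-2t)\Box .
\end{equation}
The flow preserves $\cD$. So $\cD$ is a core for $K_0$, and \eqref{K0} holds on
it.

We can now formulate the results.

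\begin{theorem}\label{main}
Let $m>0$.

{\rm(i)} $D(K_m)=D(K_0)$, and $K_m-K_0$ extends to a bounded operator on $\cH$.

{\rm(ii)} If $d=3$, this operator is not compact, not even on the radial data.

{\rm(iii)} $M_m-w$ is compact on $L^2(B)$. Let $M_{m,\ell}$ be the operator on
$L^2((0,1),r^{d-1}dr)$ induced by $M_m$ on the spherical harmonics of degree
$\ell$. No $M_{m,\ell}$ is a multiplication operator, and $M_{m,\ell}\to w$ in
norm for $\ell\to\infty$.
\end{theorem}

The three parts are proved in Sections 4, 5 and 6, after the reduction in
Section 3. The calculations with special functions are collected in Appendices A
and B. From now on, $m>0$ is fixed.

\section{The singular Green operator on the light cone}

Let $O_-=O\cap\{t<0\}$. Its lower boundary consists of the points
$(u-1,u\theta)$ with $0\le u\le1$, $\theta\in S$. For a smooth function $\phi$
on $\R^{1+d}$ we put
\[
\gamma\phi(u,\theta)=u^\nu\phi(u-1,u\theta).
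\]
When $\phi$ vanishes on the rim $\{0\}\times S$, $\gamma\phi$ lies in the space
$\cE$ of functions $\psi=u^\nu g$ with $g\in C^\infty([0,1]\times S)$ and
$g(1,\cdot)=0$. If $(\Box+m^2)\phi=0$ and $\phi'$ vanishes on the rim, Green's
formula on $O_-$ reads
\begin{equation}\label{green}
i\int_B(\bar\phi\,\partial_t\phi'-\partial_t\bar\phi\,\phi')\big|_{t=0}dx
=2i\int\overline{\gamma\phi}\;\partial_u\gamma\phi'\,du\,d\theta
+i\int_{O_-}\bar\phi\,(\Box+m^2)\phi'.
\end{equation}

Set $y=\log\frac u{1-u}$. We represent $\psi\in\cE$ by the element
\begin{equation}\label{v}
v(\lambda)=\Bigl(\frac\lambda\pi\coth\pi\lambda\Bigr)^{1/2}
\int_\R e^{i\lambda y}\psi\,dy\quad\text{of}\quad \cL=L^2(\R;L^2(S)).
\end{equation}
On $\cL$ we have the multiplication operators $\hat Z=\tanh\pi\lambda$ and
$\hat K=2\pi\lambda$, which are related as in \eqref{Km}. By Plancherel's
theorem,
\begin{equation}\label{planch}
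2i\int\bar\psi\,\psi'_u\,du\,d\theta=\ang{v,\hat Zv'},\qquad
\|v\|^2\le C\int(|\psi|^2+|\psi_y|^2)\,dy\,d\theta ,
\end{equation}
and $\hat K$ represents $2\pi i\,u(1-u)\partial_u$. For $f\in\cD$, let $\phi_f$
be the solution of $(\Box+m^2)\phi=0$ with Cauchy data $f$, and let $Vf\in\cL$
represent $\gamma\phi_f$.

For $j\ge1$ and $a\in\{0,1\}$ we introduce the functions
\[
e_{j,0}(u)=u^j,\qquad
e_{j,1}(u)=\begin{cases}u^j\log u&\text{for $d$ odd},\\
u^{j-1/2}&\text{for $d$ even.}\end{cases}
\]
The Poisson operators $\Phi_{j,a}\colon L^2(S)\to\cL$ are defined through their
adjoints:
\begin{equation}\label{Phi}
\Phi_{j,a}^*v=-\int_0^1e_{j,a}(u)\,\psi_u\,du .
\end{equation}
They are calculated in Lemma \ref{basis}, which shows in particular that
$\|\Phi_{j,a}\|\le C4^j$.

\begin{proposition}\label{expansion}
For $f\in\cD$ one has $2q_m^\pm(f)=\ang{Vf,(1\pm\hat Z+G)Vf}$, where
\begin{equation}\label{G}
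G=\sum_{j\ge1}G_j,\qquad
G_j=\sum_{a,a'}\Phi_{j,a}C_{j,aa'}\Phi_{j,a'}^*,\qquad
\|C_{j,aa'}\|\le \frac{C^j}{j!^2},
\end{equation}
with compact operators $C_{j,aa'}$ on $L^2(S)$. Each $G_j$ is selfadjoint, and
commutes with rotations and with the conjugation
$v(\lambda)\mapsto\overline{v(-\lambda)}$.
\end{proposition}

\begin{proof}
Let $\psi=\gamma\phi_f$. Formula \eqref{green} with
$\phi=e^{-i\omega(p)t+ip\cdot x}$ and $\phi'=\phi_f$ gives
\[
|\omega\hat f_0(p)+i\hat f_1(p)|
=2\Bigl|\int u^\nu e^{iu(\omega-p\cdot\theta)}\psi_u\,du\,d\theta\Bigr| .
\]
So $q_m^+(f)$ is the integral \eqref{A1}, which is evaluated in Lemma
\ref{twopoint}. The first term in \eqref{A3} is $\frac12\ang{v,(1+\hat Z)v}$.

In the second term we insert the series \eqref{A2}. With
$\chi=|\theta-\theta'|^2$, the function $e_{j,a}(uu'\chi)$ is a sum of at most
three products $e_{j,a_1}(u)e_{j,a_2}(u')e_{j,a_3}(\chi)$. The zonal kernels
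$\chi^{-\nu}e_{j,a}(\chi)$ have $L^1(S)$-norm at most $C^j$, so they define
compact operators of norm at most $C^j$. This gives \eqref{G}. All the kernels
are real, symmetric and rotation invariant, and $\psi\mapsto\bar\psi$ is the
stated conjugation. It reverses $\hat Z$, so the formula for $q_m^-$ follows
from $q_m^-(f)=q_m^+(\bar f)$.
\end{proof}

\begin{proposition}\label{iso}
$V$ extends to an isomorphism of $\cH$ onto $\cL$. Moreover,
\begin{equation}\label{pos}
1-\tau\hat Z+G\ge c(1-|\tau|)\ \text{ for }|\tau|\le1,\qquad
VZ_mV^{-1}=(1+G)^{-1}\hat Z .
\end{equation}
\end{proposition}

\begin{proof}
We first show that $V\cD$ is dense. Let $\phi$ be a smooth solution vanishing on
the rim, and write $\gamma\phi=u^\nu g$. From
$|g(u)|^2\le\int_u^1s^{-2\nu}ds\int_0^1s^{2\nu}|g_s|^2ds$, \eqref{planch} and
the energy identity on $O_-$ we get
\[
\|v\|^2\le C\int u^{2\nu}|g_u|^2du\,d\theta
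\le C\int_B(|\partial_t\phi|^2+|\nabla\phi|^2+m^2|\phi|^2)\big|_{t=0}dx .
\]
Since $\cD$ is dense in $H^1_0(B)\oplus L^2(B)$, an application to $\phi-\phi_f$
shows that $v$ is in the closure of $V\cD$.

To produce such solutions, put $\eta=(t+1)^2-|x|^2$. Every polynomial is
congruent modulo $\eta$ to a sum of polynomials $P$ that are homogeneous in
$(t+1,x)$ and satisfy $\Box P=0$. (This is the decomposition into harmonic
polynomials, with imaginary time.) If $P$ has degree $k$, then $P\,h(\eta)$ is a
solution when $4\eta h''+(2d+2+4k)h'+m^2h=0$, and this equation has an entire
solution with $h(0)=1$. Hence every function
$u^{\nu+\ell}(1-u)p(u)Y(\theta)$, with $p$ a polynomial and $Y$ a spherical
harmonic of degree $\ell$, is of the form $\gamma\phi$. These functions
approximate $C_0^\infty(0,1)\otimes Y$ in the norm on the right of
\eqref{planch}. So $V\cD$ is dense.

By Proposition \ref{expansion}, it follows that $1\pm\hat Z+G\ge0$ on $\cL$. A
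null vector of $1+G$ is annihilated by both operators, hence by $\hat Z$, and so
is zero. As $G$ is compact, $1+G\ge c$. The assertions now follow from
$\mu_m(f)=\ang{Vf,(1+G)Vf}$ and $\sigma(f)=\ang{Vf,\hat ZVf}$.
\end{proof}

\begin{proposition}\label{geom}
$V^{-1}\hat KV=K_0+E$, including domains, where $E$ is compact on $\cH$.
\end{proposition}

\begin{proof}
Let $f\in\cD$ and $\phi'=2\pi iX\phi_f$. Then
$\gamma\phi'=2\pi i\,u(1-u)\partial_u\gamma\phi_f$, which is represented by
$\hat KVf$. The Cauchy data of $\phi'$ are $K_0f-2\pi i(0,m^2wf_0)$, and
$(\Box+m^2)\phi'=4\pi im^2t\,\phi_f$ by \eqref{X}.

Let $E'f$ be the Cauchy data at $t=0$ of the retarded solution with source
$4\pi im^2t\,1_{O_-}\phi_f$. They are supported in $\overline B$. Their norm in
$H^1\oplus L^2$ is at most $C\sup_t\|\phi_f(t)\|_{L^2}\le C\|f\|_\cH$. Hence
$Ef=-2\pi i(0,m^2wf_0)-E'f$ defines a compact operator on $\cH$.

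Take $\phi=\phi_g$ in \eqref{green}, with $g\in\cD$. The last term equals
$\sigma(g,E'f)$, so
\[
\ang{Vg,\hat Z\hat KVf}=\sigma(g,(K_0+E)f)=\ang{Vg,\hat ZV(K_0+E)f}.
\]
Since $V\cD$ is dense and $\hat Z$ is injective, $V^{-1}\hat KV=K_0+E$ on $\cD$.
After multiplication by $i$, both operators generate strongly continuous groups,
and $\cD$ is a core for the second. Therefore they are equal.
\end{proof}

\section{The resolvent near the ends of the spectrum}

We write $\tau=\tanh\pi b$ with $b\in\R$, and set
\begin{equation}\label{Qb}
Q_b=1-\tau\hat Z=\frac{\cosh\pi(\lambda-b)}{\cosh\pi b\,\cosh\pi\lambda},\qquad
D_b=\sech^2\pi b\,\bigl((Q_b+G)^{-1}-Q_b^{-1}\bigr).
\end{equation}
By \eqref{pos}, the difference of the integrals \eqref{Km} for $VK_mV^{-1}$ and
for $\hat K$, both taken over $|\tau|\le\tanh\pi T$, is
\begin{equation}\label{diff}
\pi\int_{-T}^TD_b\,\hat Z\,db .
\end{equation}
From \eqref{pos} one has $\|D_b\|\le C$, which is not enough. We need to know
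that $D_b$ is concentrated near $\lambda=b$.

The operator $G$ is not small relative to $Q_b$. The following lemma, a version
of the variational description of shorted operators \cite{AT}, uses only the
range of a perturbation and one positivity condition.

\begin{lemma}\label{short}
Let $Q,Q'$ be bounded, positive and invertible. Let $\Gamma$ be bounded and
selfadjoint with range in a closed subspace $\cV$, and assume that
$Q'+\Gamma\ge0$. Put
\[
J(h)=\sup_v\bigl(2\Re\ang{h,v}-\ang{v,(Q+\Gamma)v}\bigr)-\ang{h,Q^{-1}h}.
\]
Then
\begin{align}
-J(h)&\le\sup_{p\in\cV}\bigl(2\Re\ang{p,Q^{-1}h}-\ang{p,Q^{-1}p}\bigr),
\label{low}\\
J(h)&\le\sup_{p\in\cV}\bigl(2\Re\ang{p,Q^{-1}h}
-\ang{p,(Q'^{-1}-Q^{-1})p}\bigr).\label{up}
\end{align}
\end{lemma}

\begin{proof}
The compressions of $Q^{-1}$ and $Q'^{-1}$ to $\cV$ are invertible, and $\Gamma$
vanishes on $\cV^\perp$. For \eqref{low}, choose $p\in\cV$ such that
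$v=Q^{-1}(h-p)\in\cV^\perp$. With this $v$, the expression under the supremum in
$J(h)$ equals $\ang{h-p,Q^{-1}(h-p)}$.

For \eqref{up}, let $v$ be given. Choose $p\in\cV$ such that $v'=Q'^{-1}p$ lies
in $v+\cV^\perp$. Then
\[
-\ang{v,\Gamma v}=-\ang{v',\Gamma v'}\le\ang{v',Q'v'}
=2\Re\ang{p,v}-\ang{p,Q'^{-1}p}.
\]
Now use that $2\Re\ang{h+p,v}-\ang{v,Qv}\le\ang{h+p,Q^{-1}(h+p)}$.
\end{proof}

\begin{proposition}\label{window}
Let $\Lambda_b=(1-\partial_\lambda^2)^{-1}\sech(\lambda-b)$. For all $b\in\R$
and $h\in\cL$,
\begin{equation}\label{key}
|\ang{h,D_bh}|\le C\|\Lambda_bh\|^2+Ce^{-\sqrt{|b|}}\|h\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
For bounded $b$ this follows from \eqref{pos}. The conjugation in Proposition
\ref{expansion} exchanges $b$ and $-b$. So we can assume that $b$ is large and
positive.

{\it Truncation of the series.} Let $C_0$ be the constant in Lemma \ref{markov},
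and put
\[
n=\lceil A\sqrt b\,\rceil,\qquad \eps=e^{-(2C_0+1)n},
\]
with $A\ge1$. By \eqref{G}, by \eqref{B3} with $R=\sqrt b$, and since
$j!\ge(j/e)^j$,
\begin{equation}\label{tail}
\sum_{j>n}\|Q_{2b}^{-1/2}G_jQ_{2b}^{-1/2}\|
\le Cb^4e^{16\sqrt b}\sum_{j>n}(C/A^2)^j\le\eps ,
\end{equation}
provided that $A$ is sufficiently large. We fix such an $A$; from here on the
constants may depend on it. Note that
\begin{equation}\label{Q2b}
Q_{2b}\le(1+2e^{-2\pi b})Q_b\le(1+\eps)Q_b .
\end{equation}
For $\Gamma=\sum_{j\le n}G_j$ we then get from \eqref{tail} and \eqref{pos}:
\begin{equation}\label{sandwich}
(1-2\eps)Q_b+\Gamma\le Q_b+G\le(1+2\eps)Q_b+\Gamma,\qquad
(1+\eps)Q_{2b}+\Gamma\ge0 .
\end{equation}

By Lemma \ref{basis}, the range of $\Gamma$ lies in the closed space $\cV$ of
functions $p=\varrho F$ with $F\in\cF_n\otimes L^2(S)$. Let $I$ be one of the
intervals $I_-=[b/2,b]$ and $I_+=[b,2b]$. Applying \eqref{B5} to the components
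of $F$ in an orthonormal basis of $L^2(S)$, we have
\begin{equation}\label{growth}
\|F^{(k)}(\lambda)\|\le Ce^{C_0n\sqrt{\dist(\lambda,I)/b}}\,\|F\|_{L^2(I)},
\qquad k\le2,\ \lambda\in\R .
\end{equation}
We shall use Lemma \ref{short} with $Q'=(1+\eps)Q_{2b}$, taking
$Q=(1+2\eps)Q_b$ in \eqref{low} and $Q=(1-2\eps)Q_b$ in \eqref{up}.

{\it The linear terms.} One has
\[
\sech\pi b\;Q_b^{-1}p=(\tfrac\pi4\lambda\coth\pi\lambda)^{1/2}
\sech\pi(\lambda-b)\,F .
\]
The exponent in \eqref{growth} is at most $C|\lambda-b|^{1/2}$, and
$\ang\lambda\le Cb\ang{\lambda-b}$. So this function, multiplied by
$\cosh(\lambda-b)$, has $H^2$-norm at most $C\sqrt b\,\|F\|_{L^2(I)}$. Hence,
for either interval,
\begin{equation}\label{lin}
|\ang{p,Q_b^{-1}h}|\le C\cosh\pi b\;\sqrt b\,\|F\|_{L^2(I)}\|\Lambda_bh\| .
\end{equation}

{\it The quadratic terms.} In \eqref{low} we have, by \eqref{B2},
\begin{equation}\label{quad1}
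\ang{p,Q^{-1}p}\ge cb\,\|F\|^2_{L^2(I_-)} .
\end{equation}
For \eqref{up}, observe that $Q_b/Q_{2b}\ge1+\tanh^2\pi b$ on $I_+$, by
\eqref{Qb}. Together with \eqref{Q2b}, this gives
\[
Q'^{-1}-Q^{-1}\ge\tfrac14\,1_{I_+}Q_{2b}^{-1}-C\eps\,Q_b^{-1}.
\]
We estimate both terms by \eqref{B2}. In the second we also use \eqref{growth}
and $\dist(\lambda,I_+)\le b+\dist(\lambda,[0,b])$. The result is
\begin{equation}\label{quad2}
\ang{p,(Q'^{-1}-Q^{-1})p}
\ge(cb-C\eps\,b^2e^{2C_0n})\|F\|^2_{L^2(I_+)}
\ge\tfrac12cb\,\|F\|^2_{L^2(I_+)},
\end{equation}
by the choice of $\eps$.

By \eqref{lin}--\eqref{quad2}, the suprema in \eqref{low} and \eqref{up} are
both at most $C\cosh^2\pi b\,\|\Lambda_bh\|^2$. In view of \eqref{sandwich} and
the variational formula for $\ang{h,(Q_b+G)^{-1}h}$, we obtain
\[
|\ang{h,D_bh}|\le C\|\Lambda_bh\|^2+C\eps\sech^2\pi b\,\ang{h,Q_b^{-1}h}.
\]
Since $\sech^2\pi b\;Q_b^{-1}\le2$ and $\eps\le e^{-\sqrt b}$, this shows
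\eqref{key}.
\end{proof}

This leads to part (i) of Theorem \ref{main}.

\begin{theorem}\label{bounded}
The integral $D=\pi\int_\R D_b\,db$ converges weakly to a bounded operator, and
\begin{equation}\label{final}
VK_mV^{-1}=\hat K+D\hat Z,\qquad K_m=K_0+E+V^{-1}D\hat ZV,
\end{equation}
including domains.
\end{theorem}

\begin{proof}
We have $\int\|\Lambda_bh\|^2db\le\int\|\sech(\lambda-b)h\|^2db=2\|h\|^2$. So
$\int|\ang{h,D_bh}|\,db\le C\|h\|^2$ by \eqref{key}. The $D_b$ are selfadjoint.
Hence the operators \eqref{diff} are uniformly bounded, and they converge weakly
by polarization. The description of the domains in Section 2 gives the first
formula, and Proposition \ref{geom} gives the second.
\end{proof}

For real $f\in\cD$, the relative entropy in $O$ of the coherent state defined by
$f$ with respect to the vacuum is $S_m(f)=\frac12\sigma(f,K_mf)$; see
\cite{CLR}. Therefore:

\begin{corollary}
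For real $f\in\cD$,
\[
\Bigl|S_m(f)-\pi\int_B\bigl(wf_1^2+w|\nabla f_0|^2+\nu f_0^2\bigr)dx\Bigr|
\le C\bigl(\|f_0\|_{H^{1/2}}^2+\|f_1\|_{H^{-1/2}}^2\bigr).
\]
\end{corollary}

For wave packets of high frequency concentrated at $x\in B$, the ratio of
entropy to energy thus tends to $2\pi w(x)$, whatever the mass. This is the mass
independence of the local temperature.

\section{The trace of the resolvent difference}

In this section $d=3$, and all operators are restricted to radial functions.
Then each $G_j$ has rank at most two, and $G$ is trace-class. The function
\begin{equation}\label{det}
\mathsf d(b)=\log\det\bigl(Q_b^{-1/2}(Q_b+G)Q_b^{-1/2}\bigr)
\quad\text{is even, and}\quad
\mathsf d'(b)=-\pi\Tr(D_b\hat Z).
\end{equation}
We shall show that this trace does not tend to zero for $b\to\infty$. The cause
is the mass gap.

\begin{proposition}\label{detprop}
$\mathsf d(N^2)\le-cN^2$ for all large integers $N$.
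\end{proposition}

\begin{proof}
For radial $\psi\in\cE$, put $h(k)=\int_0^1e^{iku}\psi_u\,du$. Carrying out the
angular integrations in \eqref{A1}, with $k=\omega+|p|$, and using \eqref{A4},
we find
\begin{equation}\label{radial}
\begin{aligned}
\ang{v,(1\pm\hat Z+G)v}&=8\int_m^\infty|h(\pm k)-h(\pm m^2/k)|^2\frac{dk}k,\\
\ang{v,(1\pm\hat Z)v}&=8\int_0^\infty|h(\pm k)|^2\frac{dk}k .
\end{aligned}
\end{equation}
These identities extend by continuity to $\psi\in H_0^1(0,1)$. They show that
$Q_b+G\le2Q_b$. By \eqref{tail} and \eqref{Q2b}, $Q_b^{-1/2}GQ_b^{-1/2}$ is
within $O(1)$ in trace norm of an operator of rank $O(\sqrt b)$. So the
eigenvalues larger than 1 of the operator in \eqref{det} contribute $O(\sqrt b)$
to $\mathsf d(b)$. It therefore suffices to find, for $b=N^2$, a subspace of
dimension at least $cN$ on which
\begin{equation}\label{small}
\ang{v,(Q_{-b}+G)v}\le e^{-cN}\ang{v,Q_{-b}v}.
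\end{equation}

Let $n'=\lfloor\eta N\rfloor$, where $0<\eta\le\frac14$ will be chosen below.
Let $P$ be a polynomial of degree at most $n'$, and set
$\|P\|=\max_{[-m,0]}|P|$. By Chebyshev's inequality,
$|P(\omega)|\le(C\ang\omega)^{n'}\|P\|$ for $\omega\in\C$. Define the entire
function
\[
H(\omega)=\Bigl(\frac{\sin(\zeta/N)}{\zeta/N}\Bigr)^N,\qquad
\zeta^2=(\omega-m)(\omega-m+b),
\]
and put
\[
J(k)=(k-m^2/k)\,e^{i\omega}H(\omega)P(\omega),\qquad
\omega=\tfrac12(k+m^2/k).
\]
Since $J(m^2/k)=-J(k)$, the Laurent series gives $J(k)=h(k)-h(m^2/k)$ with $h$
entire and $h(0)=0$. For $k\to\infty$ one has
$h(k)=O(|k|^{-1}e^{(|\Im k|-\Im k)/2})$. By the Paley--Wiener theorem, $h$
belongs to a function $\psi\in H^1_0(0,1)$. The corresponding $v$ form a space
of dimension $n'+1$.

For real $\omega\notin(m-2b,m)$ we have $\zeta^2\ge b|\omega-m|$, hence
$|H|\le\min(1,|\omega-m|^{-N/2})$. On the remaining interval, $|H|\le e^{b/2}$.
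So by \eqref{radial},
\begin{equation}\label{upper}
\ang{v,(Q_{-b}+G)v}\le32\int_m^\infty
\bigl(|HP(\omega)|^2+e^{-2\pi b}|HP(-\omega)|^2\bigr)\,\omega\,d\omega
\le C^{n'+1}\|P\|^2 .
\end{equation}

In the gap $[-m,m]$, which does not enter in \eqref{upper}, $\zeta$ is
imaginary. There $H\ge1$, and $H\ge e^{c_1N}$ on $[-m,0]$ with $c_1=c_1(m)>0$.
Let $T(k)=(k-m^2/k)e^{-i\omega}\overline{P(\bar\omega)}$. On the circle
$k=me^{i\vartheta}$ one has $\omega=m\cos\vartheta$ and
$JT=-4m^2\sin^2\vartheta\;H|P|^2$. Using the symmetry $k\mapsto m^2/k$, we get
\[
2\Bigl|\oint_{|k|=m}hT\,\frac{dk}k\Bigr|
=\Bigl|\oint_{|k|=m}JT\,\frac{dk}k\Bigr|\ge C^{-n'-1}e^{c_1N}\|P\|^2 .
\]
Move the contour on the left to $|k|=m/r$, where $r>1$. On this circle,
$|T|\le C_r(Cr)^{n'}\|P\|$. The Taylor series of $h$, together with \eqref{Phi}
and \eqref{B3} for $R=N\sqrt r$, gives there
\[
|h(k)|\le Cb^2e^{4b/R+R|k|}\ang{v,Q_{-b}v}^{1/2}
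=Cb^2e^{(4+m)N/\sqrt r}\ang{v,Q_{-b}v}^{1/2}.
\]
We first take $r$ large, and then $\eta$ small. For large $N$ we obtain
$\ang{v,Q_{-b}v}\ge e^{c_1N}\|P\|^2$, while the right-hand side of \eqref{upper}
is at most $e^{c_1N/2}\|P\|^2$. This proves \eqref{small}.
\end{proof}

\begin{theorem}
For $d=3$, $K_m-K_0$ is not compact on the radial data.
\end{theorem}

\begin{proof}
Assume that it is, and put $K=VK_mV^{-1}$. Then $K-\hat K$ is compact, by
Proposition \ref{geom}. From \eqref{pos} and \eqref{Qb},
\[
D_b\hat Z=\tanh(\tfrac12K-\pi b)-\tanh(\tfrac12\hat K-\pi b)
=\int_\R\frac{e^{isK}-e^{is\hat K}}{i\sinh\pi s}\,e^{-2\pi ibs}\,ds .
\]
By Duhamel's formula, $e^{isK}-e^{is\hat K}$ is $O(|s|)$, and the compactness
makes it norm continuous. So $\|D_b\hat Z\|\to0$ for $b\to\infty$, by the
Riemann--Lebesgue lemma.

It remains to pass from the norm to the trace. The operators $\Lambda_b$ are
Hilbert--Schmidt and unitarily equivalent to one another. By \eqref{key} and the
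min-max principle, the singular values satisfy
$s_k(D_b)\le\beta_k+Ce^{-\sqrt b}$ with a fixed summable sequence $\beta_k$.
Hence $\sum_{k\le b}s_k(D_b\hat Z)\to0$. Moreover,
$s_k(D_b)\le Ce^{2\pi b}s_k(G)$ by the resolvent identity, and
$s_{2j+1}(G)\le C^{j+1}/j!^2$. Hence also $\sum_{k>b}s_k(D_b\hat Z)\to0$.

Thus $\mathsf d'(b)\to0$, so $\mathsf d(b)=o(b)$. This contradicts Proposition
\ref{detprop}.
\end{proof}

\section{The component acting on the momentum data}

We return to general $d\ge2$. We shall use the antilocality theorem of Segal and
Goodman \cite{SG}: if $U\in L^2(\R^d)$, and both $U$ and $\omega U$ vanish on a
nonempty open set, then $U=0$. By mollification it holds for $U$ in any Sobolev
space.

\begin{proposition}\label{notw}
For every $\ell$, $M_{m,\ell}\ne w$.
\end{proposition}

\begin{proof}
Fix a real normalized spherical harmonic $Y$ of degree $\ell$. Assume that
$M_mg=wg$ for all $g\in C_0^\infty(B)$ of the form $g_0(r)Y(\theta)$. Let
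$\mathcal U$ be the space of the Schwartz functions $U=\omega^{-1}g$, for such
$g$, that satisfy $\int_SYU\,d\theta=0$. They vanish on $S$.

For $U\in\mathcal U$, the data $f=(i1_BU,0)$ belong to $\cH$, and
$Z_mf=(0,g)\in D(K_m)$ by the definition of $Z_m$. Since $K_mZ_m$ is symmetric
with respect to $\mu_m$, the form
\[
\mu_m(f,K_mZ_mf')=2\pi\int_B\bar U\;\omega w\omega U'\,dx
\]
is Hermitian on $\mathcal U$. A calculation in the Fourier variable gives
\[
\omega w\omega=-\Div w\nabla+m^2w+\nu+\tfrac12m^2\omega^{-2}.
\]
(This operator was considered in the first arXiv version of \cite{LM}.) The
differential part gives a Hermitian form on $B$, because $w=0$ on $S$. So does
$1_B\omega^{-2}1_B$. Hence $\ang{1_BU,\omega^{-2}1_{B^c}U'}$ is Hermitian on
$\mathcal U$.

By separation of variables, this form equals
$\overline{\ang{h_1,U}}\ang{h_2,U'}$, where
\[
h_1=1_B\,r^{1-d/2}\,\mathrm I_{\ell+d/2-1}(mr)\,Y,\qquad
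h_2=1_{B^c}\,r^{1-d/2}\,\mathrm K_{\ell+d/2-1}(mr)\,Y
\]
with the modified Bessel functions $\mathrm I$, $\mathrm K$. The two functionals
must then be linearly dependent on $\mathcal U$. So there is a nonzero
combination $h=c_1h_1+c_2h_2+c_3Y\delta_S$ such that $\omega^{-1}h=0$ in $B$.
Since $\omega^2$ is local, $\omega h=0$ in $B$. But also $\omega^2h=0$ in $B$.
Antilocality gives $\omega h=0$, a contradiction.
\end{proof}

We can now finish the proof of Theorem \ref{main}. By Theorem \ref{bounded},
$M_m-w$ is bounded from $H^{-1/2}$ to $H^{1/2}$, with supports in $\overline B$.
It is therefore compact on $L^2(B)$, and its restrictions to the mutually
orthogonal sectors tend to zero in norm. If $M_{m,\ell}$ were a multiplication
operator, then $M_{m,\ell}-w$ would be a compact multiplication operator, hence
zero. This is excluded by Proposition \ref{notw}, and (iii) follows. In
particular, infinitely many of the $M_{m,\ell}$ are distinct.

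\appendix

\section{The structure of the two-point function on the cone}

For $\psi\in\cE$ and $\omega=(m^2+|p|^2)^{1/2}$ we consider
\begin{equation}\label{A1}
q(\psi)=4\int\Bigl|\int u^\nu e^{iu(\omega-p\cdot\theta)}\psi_u\,du\,d\theta
\Bigr|^2\frac{dp}{2\omega(2\pi)^d}.
\end{equation}
For $\epsilon>0$ and $z=|x|^2-(t-i\epsilon)^2$, the two-point function is
\[
\int\frac{e^{-i\omega(t-i\epsilon)+ip\cdot x}}{2\omega(2\pi)^d}\,dp
=\frac{m^\nu\,\mathrm K_\nu(m\sqrt z)}{(2\pi)^{\nu+1}z^{\nu/2}}
=z^{-\nu}\bigl(c_\nu+\rho(z)\bigr),\qquad
c_\nu=\frac{\Gamma(\nu)}{4\pi^{\nu+1}} .
\]
The series for $\mathrm K_\nu$, with $\nu$ an integer or a half-integer, gives
\begin{equation}\label{A2}
\rho(z)=\sum_{j\ge1}\sum_a\beta_{j,a}\,e_{j,a}(z),\qquad
\beta_{j,a}\in\R,\quad|\beta_{j,a}|\le C^j/j!^2 .
\end{equation}

\begin{lemma}\label{twopoint}
With $\chi=|\theta-\theta'|^2$,
\begin{equation}\label{A3}
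q(\psi)=\hat q(\psi)+4\int\overline{\psi_u(u,\theta)}\,\psi_u(u',\theta')\,
\chi^{-\nu}\rho(uu'\chi)\,du\,d\theta\,du'd\theta',
\end{equation}
where
\begin{equation}\label{A4}
\hat q(\psi)=\frac1\pi\int_0^\infty
\Bigl\|\int_0^1e^{iku}\psi_u\,du\Bigr\|_{L^2(S)}^2\frac{dk}k
=\tfrac12\ang{v,(1+\hat Z)v}.
\end{equation}
\end{lemma}

\begin{proof}
Insert $e^{-\epsilon\omega}$ in \eqref{A1} and let $\epsilon\to0$. The kernel
acting on $\psi_u$ is
\[
4(\chi+\delta)^{-\nu}\bigl(c_\nu+\rho(uu'(\chi+\delta))\bigr),\qquad
\delta=\frac{\epsilon(\epsilon+2i(u-u'))}{uu'},\quad\Re\delta>0 .
\]
Note that $\psi_u$ and $\nabla_\theta\psi_u$ are $O(u^{\nu-1})$. Since
$\rho(z)=O(|z|^{1/4})$, the part containing $\rho$ is dominated by
$C\chi^{1/4-\nu}$, which is integrable on $S$. It gives the second term in
\eqref{A3}.

In the part containing $c_\nu$, we may replace $\psi_u(u',\theta')$ by
$\psi_u(u',\theta)$. Indeed, the difference is $O(u'^{\,\nu-1}\chi^{1/2})$, so
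dominated convergence applies to it, and the limit vanishes because
$\int\psi_u\,du=0$. Next,
\[
4c_\nu\int_S(\chi+\delta)^{-\nu}d\theta'
=\frac1\pi\int_0^4\frac{\chi^{\nu-1}(1-\chi/4)^{\nu-1}}{(\chi+\delta)^\nu}\,d\chi
=-\frac1\pi\log\delta+r(\delta).
\]
Here $r(\delta)$ has a limit for $\delta\to0$ in $\Re\delta>0$, and
$r(\delta)=O(1+\log_+|\delta|)$. Kernels that depend on only one of the
variables $u,u'$ contribute zero. We are therefore left with the kernel
\[
-\frac1\pi\log\bigl(\tfrac\epsilon2+i(u-u')\bigr)
=\frac1\pi\int_0^\infty\bigl(e^{-k\epsilon/2-ik(u-u')}-e^{-k}\bigr)\frac{dk}k,
\]
which gives $\hat q(\psi)$.

Finally, $u-u'=2\sinh\frac{y-y'}2\,(u(1-u)u'(1-u'))^{1/2}$. After two
integrations by parts, the kernel of $\hat q$ acting on $\psi$ in the variable
$y$ is
\[
-\frac1{4\pi\sinh^2\frac12(y-y'-i0)}
=\frac1\pi\int_\R\frac{\lambda}{1-e^{-2\pi\lambda}}\,e^{-i\lambda(y-y')}d\lambda .
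\]
In view of \eqref{v}, this shows the second identity in \eqref{A4}.
\end{proof}

\section{Formulas and estimates for the Poisson operators}

Define, for $\alpha>0$,
\[
\varrho(\lambda)=\Bigl(\frac{\pi\lambda}{2\sinh2\pi\lambda}\Bigr)^{1/2},\qquad
F_\alpha(\lambda)=\frac{\Gamma(\alpha+i\lambda)}{\Gamma(\alpha)\Gamma(1+i\lambda)},
\qquad
\Theta(s)=\begin{cases}\Gamma'(1+s)/\Gamma(1+s),&d\text{ odd},\\
\Gamma(\frac12+s)/\Gamma(1+s),&d\text{ even.}\end{cases}
\]
Let $\cF_n$ be the space of functions
$p_1(\lambda)+p_2(\lambda)\Theta(i\lambda)$, with polynomials $p_1,p_2$ of
degree at most $n$. Put $F_{j,0}=F_j$. Put
$F_{j,1}=\partial_\alpha F_\alpha|_{\alpha=j}$ for $d$ odd, and
$F_{j,1}=F_{j-1/2}$ for $d$ even. Directly from \eqref{Qb} one has, for $b\ge0$,
\begin{equation}\label{B2}
c\le\frac{\varrho^2Q_b^{-1}}{\ang\lambda\,e^{-2\pi\dist(\lambda,[0,b])}}\le C .
\end{equation}

\begin{lemma}\label{basis}
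One has $\Phi_{j,a}g=\varrho F_{j,a}\,g$ for $g\in L^2(S)$, and
$F_{j,a}\in\cF_j$. For $R\ge4$ and $b\in\R$,
\begin{equation}\label{B3}
\|Q_b^{-1/2}\Phi_{j,a}\|\le C\ang b^2R^je^{4|b|/R},
\end{equation}
with $C$ independent of $j$, $R$ and $b$.
\end{lemma}

\begin{proof}
Fourier inversion in \eqref{v} and the Beta integral give
$-\int u^\alpha\psi_u\,du=\int\varrho\,\overline{F_\alpha}\,v\,d\lambda$. This
identity and its $\alpha$-derivative yield the formula for $\Phi_{j,a}$. We have
\[
F_1=1,\qquad F_{\alpha+1}=\Bigl(1+\frac{i\lambda}\alpha\Bigr)F_\alpha,\qquad
\partial_\alpha F_\alpha=F_\alpha\Bigl(\frac{\Gamma'}\Gamma(\alpha+i\lambda)
-\frac{\Gamma'}\Gamma(\alpha)\Bigr).
\]
With the recursion formula for $\Gamma'/\Gamma$, this shows that
$F_{j,a}\in\cF_j$.

Moreover, $|F_{1/2}|^2=\tanh(\pi\lambda)/(\pi\lambda)\le1$, and
$|\partial_\alpha F_\alpha|\le2|\lambda||F_\alpha|$ for $\alpha\ge1$. Hence
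\[
|F_{j,a}(\lambda)|\le2\ang\lambda\binom{j+2|\lambda|}{j}
\le2\ang\lambda R^j(1-1/R)^{-1-2|\lambda|}
\le C\ang\lambda R^je^{4|\lambda|/R},
\]
by the binomial series. Now \eqref{B3} follows from \eqref{B2} and its
reflection in $b$ and $\lambda$.
\end{proof}

The next lemma extends the inequalities of Chebyshev and Markov from polynomials
to $\cF_n$. We use the two-constants theorem (see \cite{R}) in the following
form. Let $F$ be holomorphic in a fixed domain and bounded by $C^n$ on each
compact subset, with $C$ depending on the subset. If $|F|\le\delta$ on a fixed
segment, then $|F|\le C^n\delta^\kappa$ on any fixed compact subset, for some
$\kappa\in(0,1)$ and a new $C$.

\begin{lemma}\label{markov}
There are constants $C_0,c_0,b_0$, depending only on $d$, with the following
property. Let $b\ge b_0$ and $\sqrt b\le n\le c_0b$, and let $I$ be $[b/2,b]$ or
$[b,2b]$. Then for $F\in\cF_n$ and $|\Im\lambda|\le\frac14$,
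\begin{equation}\label{B4}
|F(\lambda)|\le e^{C_0n\sqrt{\dist(\lambda,I)/b}}\,\max_I|F| .
\end{equation}
If moreover $n\le A'\sqrt b$, then for real $\lambda$ and $k\le2$,
\begin{equation}\label{B5}
|F^{(k)}(\lambda)|\le C(A')\,e^{C_0n\sqrt{\dist(\lambda,I)/b}}\,\|F\|_{L^2(I)} .
\end{equation}
\end{lemma}

\begin{proof}
In the variable $z=i\lambda/b$, the interval becomes a fixed segment $J$ on the
positive imaginary axis. Write $F=P_1+P_2L$, with polynomials $P_1(z),P_2(z)$ of
degree at most $n$, where $L$ and its companions $L_\pm$ are defined by
\[
\begin{aligned}
L&=\Theta(bz)-\log b,& L_\pm&=\frac{\Gamma'}\Gamma(-bz)-\log b\pm i\pi
&&\text{for $d$ odd},\\
L&=\sqrt b\;\Theta(bz),& L_\pm&=\mp i\sqrt b\,
\frac{\Gamma(-bz)}{\Gamma(\frac12-bz)}&&\text{for $d$ even}.
\end{aligned}
\]
By Stirling's formula, $L$ is locally bounded on $\C\setminus(-\infty,0]$, and
$L_\pm$ are locally bounded on $\C\setminus[0,\infty)$, uniformly in $b$. Also
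$|L_+-L_-|\ge c$ on $J$. By the reflection formula for the Gamma function,
$|L-L_\pm|\le Ce^{-\pi b}$ on $\pm J$.

Normalize $F$ so that $\max_J(|P_1|+|P_2|)=1$. Then $P_1$ and $P_2$ are bounded
by $(C\ang z)^n$. Put $Y=\max_J|F|$, $\delta=Y+e^{-\pi b}$ and
$F_\pm=P_1+P_2L_\pm$. On $J$ we have $|F_+|\le C\delta$.

The two-constants theorem in $\C\setminus(-\infty,0]$ gives
$|F|\le C^n\delta^\kappa$ on $-J$, so $F_-$ satisfies such a bound there. A
second application, to $F_-$ in $\C\setminus[0,\infty)$, gives
$|F_-|\le C^n\delta^{\kappa'}$ on $J$. Since $|L_+-L_-|\ge c$, we can solve for
$P_1,P_2$ on $J$, and we find $1\le C^n\delta^{\kappa'}$. For small $c_0$ this
implies $Y\ge C^{-n}$.

It follows that $|F|\le C^nY$ where $\dist(z,J)\le\frac14$. In this region we
compare the subharmonic function $\log|F/Y|$ with $Cn$ times the Green's
function of $\C\setminus J$ with pole at infinity. The latter is
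$O(\dist(z,J)^{1/2})$, so \eqref{B4} holds there. In the rest of the strip we
have $|L|\le C\sqrt b\,\ang z$, so $|F|\le(C\ang z)^{n+1}Y$, which again implies
\eqref{B4}.

If $n\le A'\sqrt b$, Cauchy's estimates on discs of radius $\frac14$ give
\eqref{B5} with $\max_I|F|$ in place of the $L^2$-norm. In particular,
$|F'|\le C(A')\max_I|F|$ on $I$. Hence $\max_I|F|\le C(A')\|F\|_{L^2(I)}$, and
\eqref{B5} follows.
\end{proof}

\end{document}
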